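# Packing Equal Balls into a Box Is NP-Hard

Claude

*Autonomous unpublished manuscript*

**Abstract.** Do $k$ unit balls fit into a given rectangular box? We prove that this question is NP-hard in every fixed dimension $d\ge 3$. The box is empty and the balls are identical, so a three-dimensional instance consists of just four numbers, written in binary. It is even NP-hard to distinguish boxes that hold $k$ balls from boxes that hold fewer than $k-k^{1/4}$.

The proof uses a thin box in which exponentially many grids of different shapes have almost the same density. Our main geometric result says that every almost optimal packing of this box has approximately the size of one of these grids. Choosing the best grid then encodes a quadratic congruence. The case $d=2$ remains open.

## 1 Introduction

The densest packing of equal balls in the whole space is known by Hales's proof of the Kepler conjecture [11]. The finite question, how many oranges fit into a crate, is much less understood. Optimal arrangements depend irregularly on the sides of the crate, and most records come from numerical search. We study the computational complexity of this question. A unit ball is an open ball of radius one.

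> **Ball Packing** (in dimension $d$)
>
> *Input:* Positive rationals $a_1,\dots,a_d$ and an integer $k$, in binary.
>
> *Task:* Decide whether $[0,a_1]\times\dots\times[0,a_d]$ contains $k$ pairwise disjoint unit balls.

Fomin, Golovach, Inamdar, Saurabh, and Zehavi [8] point out that the complexity of this problem is open for $d=2$. They prove NP-hardness when the rectangle already contains a prescribed packing, from which their gadgets are built. An empty box offers nothing to build gadgets from. A reduction must instead control the optimal packings of exponentially many freely placed balls. To our knowledge, NP-hardness was not known in any fixed dimension.

**Related Work on Geometric Packing.** Hardness proofs for packing usually store the instance in the pieces or in the container. Disks of different radii are hard to pack into a square [6] or a disk [7]. Packing convex polygons into a square with rotations is $\exists\mathbb R$-complete [1]. For identical pieces, Allen and Iacono [3] proved hardness of packing copies of a polygon into a simple polygon, and Abrahamsen and Stade [2] proved it for unit squares. The containers in both reductions have unboundedly many vertices.

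Our proof draws on several earlier ideas. Molnár [14] determined the densest packings of unit balls in slabs of thickness up to $2+\sqrt2$. Just above this thickness, physicists have identified a *rhombic bilayer* and its zigzag variants [9, 16]. We mix two orientations of that structure in thin bands, as in the theory of twinned crystals of Ball and James [4]. Our rigidity argument is in the spirit of the estimates of John [12] and of Friesecke, James, and Müller [10], and of Theil's crystallization theorem [17], although it does not invoke them. We reduce from a problem of Manders and Adleman [13], which is also the standard source of hardness for polynomial optimization in two integer variables [5].

**Our Results.** Let $\mathsf{OPT}$ denote the maximum number of unit balls that fit into the box.

**Theorem 1.** *For every fixed $d\ge3$, Ball Packing is NP-hard. Moreover, it is NP-hard to distinguish instances with $\mathsf{OPT}\ge k$ from instances with $\mathsf{OPT}<k-k^{1/4}$, even when all but two sides of the box are shorter than $7/2$.*

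The reduction is deterministic and many-one. It relies on a structural theorem, which we state at a more convenient scale. For $0<\eta<1$ put
$$h=\sqrt{1+\eta},\qquad \Delta=\sqrt{1-\eta^2}.$$
An *$(A,B,\eta)$-configuration* is a subset of $[\frac12,A-\frac12]\times[\frac12,B-\frac12]\times[0,h]$ whose points have pairwise distances at least $\sqrt2$.

**Theorem 2.** *Let $M$ be a sufficiently large integer, and let*
$$M^{60}\le B\le A,\qquad 0<\eta\le 3M^{-60},\qquad \eta A\le M^{49}.\tag{1}$$
*If some $(A,B,\eta)$-configuration has at least $AB/\Delta-3M^{49}$ points, then there are positive integers $p,q$ with*
$$|pq-AB/\Delta|=O(M^{54})\qquad\text{and}\qquad |q-B|\le \eta B/2+O(1).$$

The error $O(M^{54})$ is far smaller than the number of points in a single row or column. This is what makes the arithmetic of $p$ and $q$ visible. We have not optimized the exponents.

## 2 Preliminaries

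**Balls and boxes.** Scaling by $\sqrt2$ identifies $(A,B,\eta)$-configurations with the sets of centers of unit ball packings in a box with sides
$$2+\sqrt2(A-1),\qquad 2+\sqrt2(B-1),\qquad 2+\sqrt2\,h.\tag{2}$$
Constants hidden in $O(\cdot)$ are absolute, and $o(1)$ refers to $M\to\infty$. Throughout, $X=M^{49}$.

**Quadratic congruences.** The following is our source problem.

**Proposition 1** ([13]). *Given integers $\alpha,\gamma\ge0$ and $\beta\ge1$ in binary, it is NP-complete to decide whether some integer $t$ with $0\le t\le\gamma$ satisfies $t^2\equiv\alpha\pmod\beta$.*

We may assume $\alpha,\gamma<\beta$, and we may replace the range by $|t|\le\gamma$.

**Triangles.** A triangle with sides $c_i$ and opposite angles $\varphi_i$ has area $\frac14\sum c_i^2\cot\varphi_i$. We use the Neuberg–Pedoe inequality in the following form.

**Proposition 2** ([15]). *If a triangle $T$ has angles $\varphi_1,\varphi_2,\varphi_3$ and a triangle $T'$ has squared sides $\ell_1,\ell_2,\ell_3$, then $\frac14\sum\ell_i\cot\varphi_i\ge\operatorname{area}(T')$. Equality holds only if the triangles are similar, with sides corresponding by index.*

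**Motions.** A *motion* is an orientation-preserving isometry of the plane. Let $\Gamma$ be the group of motions preserving $\mathbb Z^2$. For motions $g,g'$ and a compact set $S$, define
$$\operatorname{dist}_S(g,g')=\min_{\psi\in\Gamma}\ \max_{x\in S}|g(x)-\psi g'(x)|.$$
For a square $S$, we write $tS$ for the concentric square that is $t$ times larger.

**Observation 1.**

- (a) *Two motions that differ by at most $\varepsilon$ on a square $S$ differ by at most $t\varepsilon$ on $tS$, for $t\ge1$. If they differ by at most $\varepsilon$ at two points at distance $\rho$, they differ by $O(\varepsilon)$ within distance $O(\rho)$ of these points.*
- (b) *Every non-identity element of $\Gamma$ moves some point of every unit square by at least $1$.*

Part (a) holds because the difference of two motions is a complex affine function. Part (b) holds because such an element is a nonzero integer translation or a rotation by $\pm\pi/2$ or $\pi$.

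## 3 Hardness of Ball Packing

In this section we derive Theorem 1 from Theorem 2.

**Proof of Theorem 1: Overview.** Take a planar grid of rectangles with sides $\sqrt{1+\eta}$ and $\sqrt{1-\eta}$, and lift its vertices to heights $0$ and $h$ in a checkerboard pattern. All distances are at least $\sqrt2$, and each point uses area $\Delta$. The long sides of the rectangles may be horizontal or vertical. Alternating between these two choices in diagonal bands produces every intermediate aspect ratio with very little loss of area.

Consequently, the box holds a $p\times q$ grid whenever $|q-B|$ is a little smaller than $\eta B/2$ and $pq$ is a little smaller than $AB/\Delta$. Theorem 2 is an approximate converse. We are thus looking for an integer point very close to an arc of a hyperbola. In suitable integer coordinates, this arc approximates the parabola $t^2=\alpha+\beta y$.

**Proof of Theorem 1: Constructing packings.**

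**Lemma 1.** *There is an absolute constant $C$ with the following property. Let $A\ge B\ge1$, and let $p,q,D$ be positive integers such that $\eta D\le1/C$,*
$$|q-B|\le \eta B/2-C(\eta^2B+\eta D),\tag{3}$$
$$pq\le AB/\Delta-C\left(\eta^2AB/D+\eta DA+\eta^2B^2\right).\tag{4}$$
*Then there is an $(A,B,\eta)$-configuration of $pq$ points, all at heights $0$ and $h$.*

*Proof.* Fix $\sigma\in[-1,1]$, to be chosen later. Divide the integers into blocks $\{mD+1,\dots,mD+D\}$, and let the signs $\sigma_n\in\{-1,1\}$ be constant on each block. Put $\tau_n=2-\Delta$ if $D\mid n$, and $\tau_n=\Delta$ otherwise. Define
$$f=\tfrac1{\sqrt2}(1,0),\qquad y_n=\tfrac1{\sqrt2}(\sigma_n\eta,\tau_n),\qquad Y_0=0,\qquad Y_n-Y_{n-1}=y_n.$$
For $0\le i<p$ and $0\le j<q$, place a point above $x(i,j)=(i+j)f+Y_{i-j}$. Its height is $0$ if $i+j$ is even and $h$ otherwise.

Let $\Delta'=\Delta+2(1-\Delta)/D$ and $\bar y=\frac1{\sqrt2}(\sigma\eta,\Delta')$. Choosing the signs of the blocks greedily, in both directions from $0$, we ensure that $Y_n=n\bar y+O(\eta D)$ for all $n$. With $u=f+\bar y$ and $v=f-\bar y$, this gives
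$$x(i,j)=iu+jv+O(\eta D),\tag{5}$$
where
$$|u|^2=1+\sigma\eta+O(\eta^2),\quad |v|^2=1-\sigma\eta+O(\eta^2),\quad u\cdot v=O(\eta^2),\quad |\det(u,v)|=\Delta'.$$

We check the distance between two points according to the difference of their indices, up to sign.

- For $(1,0)$ and $(0,1)$, the squared distance is $|f\pm y_n|^2+h^2\ge\frac12((1-\eta)^2+\Delta^2)+1+\eta=2$.
- For $(1,1)$, the distance is $|2f|=\sqrt2$.
- For $(1,-1)$, the distance is $|y_n+y_{n+1}|$. If $D\nmid n$, the two signs agree, and its square is at least $2\eta^2+2\Delta^2=2$. If $D\mid n$, then $\tau_n+\tau_{n+1}\ge2$, which also suffices.
- In all other cases, (5) gives distance at least $2-O(\eta D)>\sqrt2$.

Rotate the plane so that $u$ is horizontal. By (5), the points $x(i,j)$ have vertical extent at most $q\Delta'/|u|-1+C'\eta D$, for an absolute constant $C'$. Their horizontal extent is at most $p|u|-1+O(\eta^2B+\eta D)$.

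The quantity $q\Delta'/|u|=q(1-\sigma\eta/2+O(\eta^2))$ is continuous in $\sigma$. By (3), we can choose $\sigma$ so that it equals $B-C'\eta D$. Then the vertical extent is at most $B-1$, and
$$p|u|=\frac{pq\Delta'}{B-C'\eta D}=\frac{pq\Delta}{B}\left(1+O\!\left(\frac{\eta^2}D+\frac{\eta D}B\right)\right).$$
By (4), the horizontal extent is at most $A-1$ when $C$ is large enough. A translation completes the construction. ∎

**Proof of Theorem 1: The reduction.** Let $(\alpha,\beta,\gamma)$ be an instance of the problem in Proposition 1. Put $M=M_0\beta^4$, where the integer $M_0$ is a sufficiently large absolute constant. Let $\lambda=M^{12}$, so that $X=M\lambda^4$ and $\beta^2\le\sqrt M$. Define
$$q_0=\beta\lambda^7,\qquad p_0=\beta\lambda^8+\beta\lambda^5,\qquad n=p_0q_0-\alpha\lambda^5,$$
$$\eta=\frac{2\gamma+1}{\beta\lambda^5},\qquad B=q_0,\qquad A=\frac{\Delta(n+X)}B,\qquad k=n-X.$$
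Then
$$AB/\Delta=n+X,\qquad \eta B/2=(\gamma+\tfrac12)\lambda^2.\tag{6}$$

We output $k$ and the sides (2), each rounded up to a rational by at most $M^{-300}$. This takes time polynomial in $\log M$, and the third side is less than $7/2$. The rounded box corresponds to parameters that exceed $A,B,\eta$ by $O(M^{-300})$. These parameters satisfy (1), and they satisfy (6) up to an additive $O(1)$.

For integers $p,q$, introduce the integer coordinates
$$x=q-q_0,\qquad t=p_0-\lambda x-p,\qquad y=x-\lambda^2t.$$
The map $(p,q)\mapsto(t,y)$ is a bijection of $\mathbb Z^2$. Expanding $pq=(p_0-\lambda x-t)(q_0+x)$ gives
$$pq-n=\alpha\lambda^5+\beta\lambda^5x-\lambda x^2-tq.\tag{7}$$
Substituting $x=\lambda^2t+y$, we obtain
$$pq-n=\lambda^5(\alpha+\beta y-t^2)-\left(2\lambda^3ty+\lambda^2t^2+\lambda y^2+ty\right).\tag{8}$$

**Proof of Theorem 1: The final step.** Suppose first that $t^2=\alpha+\beta y$ for integers $t,y$ with $|t|\le\gamma$. Then $|y|\le\beta$. The corresponding $p,q$ are positive and satisfy
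$$|q-B|\le\gamma\lambda^2+\beta,\qquad pq=n+O(\beta^2\lambda^3).$$
Apply Lemma 1 with $D=\lambda$. Since $\eta^2B+\eta D=o(1)$, condition (3) follows from (6). Each of the three error terms in (4) is $O(\beta^2\lambda^4)=o(X)$, so (4) holds too. Hence $\mathsf{OPT}\ge pq\ge k$.

Conversely, suppose that $\mathsf{OPT}\ge k-k^{1/4}$. Since $k\le M^{181}$, we have $k^{1/4}\le X/2$. Thus Theorem 2 applies to the rounded box. It gives integers $p,q$ with
$$pq-n=O(M^{54}),\qquad |x|\le(\gamma+\tfrac12)\lambda^2+O(1).$$
By (7), $tq=\beta\lambda^5x+O(\beta^2\lambda^5)$. As $q=\beta\lambda^7(1+O(\lambda^{-5}))$, it follows that
$$t=x/\lambda^2+O(\beta/\lambda^2).$$
Therefore $y=O(\beta)$, and $|t|\le\gamma$ because $t$ is an integer. Now (8) yields
$$\lambda^5\,|\alpha+\beta y-t^2|=O(M^{54}+\beta^2\lambda^3)<M^{60}=\lambda^5.$$
So $t^2=\alpha+\beta y$, and the congruence has a solution in the required range.

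This proves the theorem for $d=3$. For larger $d$, give all additional sides length $2$, which fixes the additional coordinates of every center. ∎

The same instances give a planar result with two types of points.

**Corollary 1.** *Given a rectangle with rational sides, a rational $r\in(0,2)$, and an integer $k$ in binary, it is NP-hard to decide whether the rectangle contains $k$ points, each red or blue, such that points of equal color are at distance at least $2$ and points of different colors are at distance at least $r$.*

*Proof.* Take the rectangle with sides $\sqrt2(A-1)$ and $\sqrt2(B-1)$, rounded up, and take $r=\sqrt{2(1-\eta)}$, rounded down, with the same precision as before. For yes-instances, color the points of Lemma 1 by their heights. Conversely, after scaling, a colored set lifts to a configuration with parameter $\eta'=1-r^2/2$ by placing the two colors at the two extreme heights. The argument above then applies. ∎

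## 4 The structure of almost optimal packings

In this section we prove Theorem 2. Note that (1) implies $\eta^2A=o(1)$ and $\eta^3AB=O(X)$.

**Proof of Theorem 2: Overview.** We project the configuration to the plane and remove the boundary by reflection. An area estimate shows that, apart from $O(X)$ defects, the Delaunay triangles pair up into almost square cells of small total distortion.

This local information does not yet give a grid, because a row of cells may end at a defect. We therefore fit square lattices to the points at increasingly large scales, using random segments that avoid the defects. At scale $M^{55}$, a lattice can be fitted everywhere. These lattices combine into a single $p\times q$ grid that matches our points outside a set of small perimeter. Comparing the two point counts finishes the proof.

**Proof of Theorem 2: Cells and defects.** Extend the given configuration to an inclusion-maximal one, and let $N$ be its size. Project it to $R=[0,A]\times[0,B]$. Repeated reflection in the sides of $R$ tiles the plane by *copies* of $R$. Let $P$ be the resulting planar point set. It has periods $(2A,0)$ and $(0,2B)$, with $4N$ points per period. No point of $P$ is at distance less than $1/2$ from a reflection line.

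**Observation 2.**

- (a) *Distinct points of $P$ have squared distance at least $1-\eta$. If they lie in different copies and are not mirror images in a common side of these copies, their squared distance is at least $2-\eta$.*
- (b) *The distances $c_1,c_2,c_3$ among any three points of $P$ satisfy $\sum\min(c_i^2,2)\ge4-3\eta$.*
- (c) *Every point of the plane is within distance $3$ of $P$.*

*Proof.* Within one copy, a squared distance is at least $2$ minus the squared height difference. Reflecting one of two points in a side of $R$ increases their squared distance by $4d_1d_2\ge1$, where $d_1,d_2$ are their distances from that side. Reflections in two perpendicular sides increase it by at least $2$, and copies that do not touch are far apart. This proves (a).

Three numbers in $[0,h]$ have squared differences summing to at most $2h^2$. This gives (b) for points in one copy. Any other triple contains two points in different copies that are not mirror images in a common side, so (b) follows from (a). Part (c) follows from maximality. ∎

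Fix a periodic Delaunay triangulation of $P$. It has $8N$ triangles per period, all of circumradius at most $3$. Let $\varepsilon>0$ be a small absolute constant. A triangle is *good* if its sorted side lengths differ from $1,1,\sqrt2$ by less than $\varepsilon$. A *cell* is the union of two good triangles that share their longest side. Triangles belonging to no cell are *defects*. Cells and defects together are called *faces*.

**Lemma 2.** *If $\varepsilon$ is small enough, every cell $Q$ can be assigned a number $\mu=\mu(Q)\ge0$ such that:*

- (a) *its vertices are within $O(\mu+\eta)$ of the vertices of a unit square;*
- (b) *both segments joining midpoints of opposite sides have length at most $1+\eta/2+O(\mu+\eta^2)$;*
- (c) *$\operatorname{area}(Q)\ge\Delta+\mu/5-O(\eta^3)$, with the last term replaced by $O(\eta)$ if $Q$ crosses a reflection line.*

*Proof.* The implicit constants in this proof do not depend on $\varepsilon$.

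Suppose first that $Q$ lies in one copy, and let $v_1,\dots,v_4$ be its vertices in cyclic order. Its sides have length close to $1$, so the heights of its vertices are alternately close to $0$ and to $h$. Let $z_i=O(\varepsilon+\eta)$ be the distance of the $i$th height from $\{0,h\}$, and let $Z=\sum z_i$. The separation condition gives
$$|v_{i+1}-v_i|^2\ge1-\eta+\tfrac32(z_i+z_{i+1}),\qquad |v_{i+2}-v_i|^2\ge2-(z_{i+2}-z_i)^2.\tag{9}$$
Put
$$u=\tfrac12(v_2+v_3-v_1-v_4),\quad v=\tfrac12(v_3+v_4-v_1-v_2),\quad m=\tfrac12(v_1-v_2+v_3-v_4).$$
The segments in (b) are $u$ and $v$. The sides are $u\pm m$ and $v\pm m$, the diagonals are $u\pm v$, and the area is $|\det(u,v)|$. Define
$$\xi=|u|^2-1,\qquad \zeta=|v|^2-1,\qquad \omega=u\cdot v,\qquad \mu=\xi+\zeta+Z^2/2.$$
These numbers and $|m|$ are $O(\varepsilon+\eta)$. The sum of the two diagonal inequalities in (9) gives $\mu\ge0$. Taken separately, they give $2|\omega|\le\mu+Z^2/2$.

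Let $\eta'=\eta+|m|^2$, $\xi'=\xi+\eta'$, and $\zeta'=\zeta+\eta'$. The side inequalities give
$$\xi'\ge\max\{2|u\cdot m|,\tfrac34Z\},\qquad \zeta'\ge\max\{2|v\cdot m|,\tfrac34Z\}.$$
Also $\xi'+\zeta'\le\mu+2\eta'$. Since $u,v$ are almost orthonormal, $|m|=O(\mu+\eta+|m|^2)$, and hence $|m|=O(\mu+\eta)$. It follows that $Z,\xi,\zeta,\omega$ are all $O(\mu+\eta)$, which proves (a). Moreover, $\xi\le\mu-\zeta\le\mu+\eta'$, and the same bound holds for $\zeta$. This proves (b).

Using $\xi'\zeta'\ge\frac9{16}Z^2$, we obtain
$$\begin{aligned}
\operatorname{area}(Q)^2&=(1+\xi)(1+\zeta)-\omega^2\\
&=1-\eta'^2+(1-\eta')(\mu-Z^2/2)+\xi'\zeta'-\omega^2\\
&\ge1-\eta'^2+(1-\eta')\mu-\omega^2.
\end{aligned}$$
Here $\eta'^2+\omega^2=\eta^2+O(\mu^2+\eta^3)$. For small $\varepsilon$, the last line is therefore at least $\Delta^2+\mu/2-O(\eta^3)$, and (c) follows.

Now suppose that $Q$ crosses a reflection line. By Observation 2(a), a side that crosses the line joins mirror images. Since $Q$ is close to a unit square, the opposite side crosses the line as well. Both diagonals thus have squared length at least $2-\eta$. Hence $Q$, enlarged by the factor $1+\eta$, satisfies (9) with all $z_i=0$. Apply the computation above to the enlarged cell, and add $\eta$ to the resulting value of $\mu$. ∎

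Fix such an $\varepsilon$, and set $\mu(T)=1$ for every defect $T$.

**Lemma 3.** *The sum of $\mu$ over the faces in one period is $O(X)$, and $N=AB/\Delta+O(X)$.*

*Proof.* For a triangle $T$ with sides $c_i$ and opposite angles $\varphi_i$, put
$$\ell_i=\min(c_i^2,2),\qquad W(T)=\tfrac14\sum\ell_i\cot\varphi_i.$$
Consider all triangles with circumradius at most $3$, with $\ell_i\ge1-\eta$, and with $\sum\ell_i\ge4-3\eta$. Up to congruence they form a compact family, on which $W$ is continuous. This family contains all our Delaunay triangles.

For $\eta=0$, write $\ell_i=1+y_i$, so that $y_i\in[0,1]$ and $\sum y_i\ge1$. The triangle $T'$ with squared sides $\ell_i$ satisfies
$$16\operatorname{area}(T')^2=3+\sum y_i+\sum y_i(1-y_i)+2\sum_{i<j}y_iy_j\ge4.$$
Equality requires the $\ell_i$ to be $1,1,2$. By Proposition 2, $W(T)\ge1/2$, with equality only if $T$ has sides $1,1,\sqrt2$.

By compactness, there is an absolute constant $c>0$ such that, for all small $\eta$, every triangle of the family has $W\ge\frac12-c$, and every triangle that is not good has $W\ge\frac12+7c$. A good defect shares its longest side with a triangle that is not good. So at least a quarter of the defects are not good, and the average of $W$ over the defects is at least $\frac12+c$.

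The area of one period is
$$4AB=\tfrac14\sum_e|e|^2(\cot\varphi_e+\cot\varphi_e'),$$
where $e$ ranges over the edges and $\varphi_e,\varphi'_e$ are the angles opposite $e$. The Delaunay property gives $\varphi_e+\varphi_e'\le\pi$, so every bracket is nonnegative. Replace $|e|^2$ by $\min(|e|^2,2)$ on all edges except the diagonals of cells. This does not increase the sum. Afterwards, each cell still contributes its area, and each defect $T$ contributes $W(T)$.

There are $O(AB)$ cells per period, of which $O(A)$ cross reflection lines. If $n_0$ is the number of defects, Lemma 2(c) yields
$$4AB\ge4N\Delta+cn_0+\tfrac15\sum_{\text{cells }Q}\mu(Q)-O(\eta^3AB+\eta A).$$
The last term is $O(X)$, and $N\ge AB/\Delta-3X$. Both claims follow. ∎

**Proof of Theorem 2: Local lattices.** A *square of level $j$* is a closed square of the grid $M^j\mathbb Z^2$. Two squares of the same level *touch* if they intersect. We assign an error $e(S)$ to every square $S$. We call $S$ *light* if $e(S)\le\delta:=M^{-4}$, and *heavy* otherwise. Each light square will receive a motion $g_S$ such that
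$$\operatorname{dist}_{S\cup S'}(g_S,g_{S'})\le e(S)+e(S')\quad\text{whenever light squares $S,S'$ touch.}\tag{10}$$
We regard $g_S^{-1}(\mathbb Z^2)$ as the lattice fitted to $S$.

For a square $s$ of level $0$, put
$$e(s)=C_0\Big(\eta+\sum\mu(Q)\Big),$$
where the sum is over all faces within distance $50$ of $s$, and $C_0$ is a large constant. If $s$ is light, none of these faces is a defect. By Lemma 2(a), each is within $O(e(s)/C_0)$ of a unit square. They meet side to side, and their angles force exactly four of them to meet at each vertex.

Starting from a cell that meets $s$, we can therefore lay out a block of $30\times30$ cells covering the $10$-neighborhood of $s$. Errors accumulate over a bounded number of steps. Hence there is a motion $g_s$ that maps the vertices of this block to within $O(e(s)/C_0)$ of the corresponding vertices of a block in $\mathbb Z^2$. The blocks of touching squares share a cell, so (10) holds at level $0$ if $C_0$ is large enough.

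For a square $S$ of level $j+1$, define
$$e(S)=\frac KM\sum_{s\subseteq3S}e(s),\tag{11}$$
where the sum is over squares of level $j$, and $K$ is a large absolute constant.

**Lemma 4.** *If (10) holds at level $j$, then motions can be assigned to the light squares of level $j+1$ so that (10) holds at that level. Furthermore, if $S$ and all squares of level $j$ in $3S$ are light, then $\operatorname{dist}_s(g_S,g_s)=O(M^{-2})$ for every such square $s$.*

*Proof.* The implicit constants in this proof do not depend on $K$. Let $r=M^j$, and call the squares of level $j$ *small*. Fix a light square $S$ of level $j+1$, and put $E=\sum_{s\subseteq3S}e(s)$. Then $E\le M^{-3}/K$, and at most $E/\delta\le M/K$ small squares in $3S$ are heavy.

*A rough alignment.* The square $3S$ has $3M$ rows and $3M$ columns of small squares. The rows and columns without heavy squares lie in one connected component $G$ of the touching graph of light small squares in $3S$. This component covers all but a fraction $O(1/K)$ of $3S$.

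Choose a spanning tree of $G$. Compose the motions $g_s$ with elements of $\Gamma$ so that, on every tree edge, (10) is witnessed by the identity. Summing along a path in the tree and using Observation 1(a), we get
$$|g_s-g_{s'}|\le12ME=O(M^{-2})\quad\text{on $3S$, for all }s,s'\in G.\tag{12}$$
By Observation 1(b), the identity now witnesses (10) for every touching pair in $G$. Also, (12) shows that the rotation angles of these motions differ by $O(E/r)$. On the union of $G$, define $\Phi(x)=g_s(x)$ for $x\in s$, ignoring grid lines.

*Most distances are almost preserved.* Suppose that a segment $xy$ meets only squares of $G$, and let $\sigma$ be their total error. Along the segment, the jumps of $\Phi$ have total length at most $2\sigma$. The pieces between the jumps keep their lengths, and their images have directions within $O(E/r)$ of each other. Hence
$$\big||\Phi(x)-\Phi(y)|-|x-y|\big|\le2\sigma+O\big(Mr(E/r)^2\big)\le2\sigma+E/M.$$

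Choose $x,y$ independently and uniformly in $3S$. A fixed small square meets $xy$ with probability $O(1/M)$. Indeed, if $x$ is at distance $\rho$ from the square, the conditional probability is $O(r/(r+\rho))$, and we average over $x$. So the segment meets a heavy square with probability $O(1/K)$, and the expected total error of the squares it meets is $O(E/M)$. By Markov's inequality, with probability $1-O(K^{-1/2})$, the map $\Phi$ is defined at both points and
$$\big||\Phi(x)-\Phi(y)|-|x-y|\big|\le\tau:=3\sqrt K\,E/M=3e(S)/\sqrt K.$$
Call such a pair *faithful*.

*Choosing the motion.* For large $K$, another application of Markov's inequality gives a faithful pair $a,b$ with $|a-b|\ge Mr$ such that each of $a,b$ forms a faithful pair with at least $99.9\%$ of the points of $3S$. Let $g_S$ map the ray from $a$ through $b$ to the ray from $\Phi(a)$ through $\Phi(b)$. By (12) and Observation 1(a), $|g_S-g_s|=O(M^{-2})$ on $3S$ for all $s\in G$. This proves the last assertion of the lemma.

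Let $x$ form faithful pairs with both $a$ and $b$, and let it be at distance at least $Mr/100$ from the line $ab$. The point $x'=g_S^{-1}\Phi(x)$ is within $O(M^{-2})$ of $x$, so it lies on the same side of that line. Its distances from $a$ and $b$ differ from those of $x$ by at most $2\tau$. The angles of the triangle $abx$ are bounded below by an absolute constant, so $|x'-x|=O(\tau)$. The excluded points have area at most $(3\sqrt2/50+0.018)\operatorname{area}(S)$. Thus
$$|\Phi-g_S|=O(\tau)\quad\text{on $3S$, outside a set of area at most }\tfrac18\operatorname{area}(S).\tag{13}$$

*Comparing neighbors.* Let $S'$ be a light square touching $S$, with corresponding objects $G',\Phi',\tau'$. On every small square $s\subseteq S$ belonging to both $G$ and $G'$, we have $\Phi=\psi_s\Phi'$ for some $\psi_s\in\Gamma$. Applying (12) to both $S$ and $S'$, and then Observation 1(b), shows that all $\psi_s$ equal one element $\psi$.

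By (13), $|g_S-\psi g_{S'}|=O(\tau+\tau')$ on three quarters of $S$. This set contains two points at distance at least $Mr/2$. By Observation 1(a), the bound $O(\tau+\tau')$ holds on all of $S\cup S'$. For large $K$, it is at most $e(S)+e(S')$. ∎

**Proof of Theorem 2: The global grid.** We use levels $0,\dots,55$ and call the squares of level $55$ *top squares*. From now on, we count only squares within distance $M^{56}$ of $R$.

The recursion (11) is linear. The term $\eta$ contributes $C_0\eta(9KM)^j\le\delta/2$ to the error of a square of level $j\le55$. A face $Q$ contributes $O(\mu(Q)/M^j)$ to the sum of all errors at level $j$. Only faces from $O(1)$ periods affect the squares under consideration. By Lemma 3, the number of heavy squares of level $j$ is therefore
$$O\big(X/(\delta M^j)\big)=O(M^{53-j}).$$
In particular, there are none at levels $54$ and $55$.

For each heavy square $s$, take the nine squares $S$ of the next level with $s\subseteq3S$. Let $U$ be the union of all these squares. The sum of their side lengths is $O(M^{54})$.

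Suppose that $x\notin U$ is within distance $10M^{55}$ of $R$. Every square containing $x$ is light, and so are all squares of the preceding level in its triple. We may thus apply the last assertion of Lemma 4 along a chain of squares containing $x$, from level $0$ to level $55$. This gives the following property.

> $(\ast)$ If $S$ is a top square containing $x$, then in the disk of radius $9$ around $x$, the points of $P$ correspond bijectively to those of $g_S^{-1}(\mathbb Z^2)$, with displacement $o(1)$. Cells correspond to unit squares of this lattice.

Points near the boundary of the disk may have their partners just outside it.

Next we combine the top-level motions. Take a rectangular array of top squares covering the $5M^{55}$-neighborhood of $R$. Process it row by row, composing each $g_S$ with an element of $\Gamma$ so that it agrees with the motion of one earlier side-neighbor. If (10) is witnessed by the identity for two pairs among three mutually touching squares, Observation 1 shows that the same holds for the third pair. By induction, the identity witnesses (10) for all touching pairs.

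Let $\chi_S$ be a smooth partition of unity, with $\chi_S$ supported in the interior of $3S$ and $|\nabla\chi_S|=O(M^{-55})$. Put $w=\sum_S\chi_Sg_S$. On each top square $S$ meeting the $M^{55}$-neighborhood of $R$,
$$w=g_S+O(\delta),\qquad Dw=Dg_S+O(\delta M^{-55}).\tag{14}$$
In particular, $w$ is an orientation-preserving local diffeomorphism there.

**Lemma 5.** *The curve $w(\partial R)$ runs once around the boundary of an axis-parallel rectangle $R^*$, staying within distance $0.1$ of it. The corners of $R^*$ lie in $(\mathbb Z+\frac12)^2$, and its side lengths are integers $p=(1+o(1))A$ and $q=(1+o(1))B$.*

*Proof.* Let $L$ be the line supporting a side of $R$, let $S$ be a top square meeting that side, and let $x\in(L\cap S)\setminus U$. By $(\ast)$, within distance $8$ of $x$, the lattice $g_S^{-1}(\mathbb Z^2)$ has no point in a strip of width $1-o(1)$ centered on $L$.

Take the family of rows of this lattice that forms an angle $\theta\le\pi/4$ with $L$. Consecutive points in a row cannot lie on opposite sides of the strip, because $\sin\theta\le1/\sqrt2$. Hence the rectangle of size $10\times(1-o(1))$ in the strip, centered at $x$, lies between two consecutive rows. This gives
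$$10\sin\theta+(1-o(1))\cos\theta\le1.$$
Thus $\theta=o(1)$, and $x$ is within $o(1)$ of the line midway between the two rows.

The coordinate of $g_S$ transverse to these rows is an affine function on $L\cap S$. We have shown that it is within $o(1)$ of $\mathbb Z+\frac12$ outside $U$, which covers only a fraction $O(1/M)$ of $L\cap S$. If this function varied by more than $0.01$, a constant fraction of its values would be at distance at least $0.001$ from $\mathbb Z+\frac12$. So it stays within $0.02$ of a single element of $\mathbb Z+\frac12$.

The motions of consecutive top squares agree up to $O(\delta)$. Hence $w$ maps the entire side into the $0.03$-neighborhood of one axis-parallel line with coordinate in $\mathbb Z+\frac12$. By (14), the image advances along that line with speed $1+o(1)$. At each corner, it turns by $\pi/2+o(1)$ in the same direction as $\partial R$. The lemma follows. ∎

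**Proof of Theorem 2: Putting it all together.** Let $P^*=\{x\in R:w(x)\in\mathbb Z^2\}$. Since $w$ is an orientation-preserving local diffeomorphism, the number of preimages in $R$ of a lattice point equals the winding number of $w(\partial R)$ around it. By Lemma 5, $w$ maps $P^*$ bijectively onto $R^*\cap\mathbb Z^2$. Thus $|P^*|=pq$.

*Counting points.* Outside $U$, property $(\ast)$ and (14) pair the points of $P\cap R$ with those of $P^*$ at distance $o(1)$. No pair is separated by $\partial R$, because $P$ keeps distance $1/2$ from it. Only $O(M^{54})$ pairs are separated by $\partial U$. So the two sets have the same number of points outside $U$, up to $O(M^{54})$.

The maximal squares forming $U$ have disjoint interiors. Let $V$ be the intersection of $R$ with one of them, of side $\rho$. On $V$, the map $w$ is within $O(\delta)$ of a motion, so
$$|P^*\cap V|=\operatorname{area}(V)+O(\rho).$$
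Summing angles shows that $V$ contains $2|P\cap V|+O(\rho)$ Delaunay triangles. Each cell $Q$ has area $1+O(\eta+\mu(Q))$, and each defect has area $O(1)$. Hence
$$|P\cap V|=\operatorname{area}(V)+O\Big(\rho+\eta\rho^2+\sum_{\text{faces }Q\subseteq V}\mu(Q)\Big).$$
Here $\eta\rho\le1$. Summing over all $V$ and using Lemma 3, we conclude that
$$pq=N+O(M^{54})=AB/\Delta+O(M^{54}).\tag{15}$$

*Bounding $q$.* The lattice points of $R^*$ span $q-1$ rows of $p-1$ unit squares. The set $w(U\cap R)$ is covered by $O(M^{54})$ sets of total diameter $O(M^{54})=o(q)$. So at least $q/2$ of the rows stay at distance at least $2$ from it.

By $(\ast)$, each such row corresponds to a sequence of cells in which consecutive cells share a side. The midpoints of the shared sides form a path whose ends are within $O(1)$ of the two vertical sides of $R$. Different rows use different cells. By Lemma 3, in one of these rows the sum of $\mu$ is $O(X/q)=O(1)$. Lemma 2(b) bounds the length of its path. Since $\eta^2p=o(1)$, we obtain the first inequality below, and the same argument for columns gives the second:
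$$A\le p(1+\eta/2)+O(1),\qquad B\le q(1+\eta/2)+O(1).$$
The second inequality gives $q\ge B-\eta B/2-O(1)$. The first, together with (15), gives
$$q\le\frac{\big(AB/\Delta+O(M^{54})\big)(1+\eta/2)}{A-O(1)}=B+\eta B/2+O(1).$$
This completes the proof of Theorem 2. ∎

## 5 Conclusion and open questions

Theorem 1 shows that packing equal balls into an empty box is NP-hard in every fixed dimension from three on. It does not settle the planar problem discussed in [8]. Our reduction needs a dense packing whose aspect ratio can change at almost no cost in area. The bilayer has this property, and the hexagonal packing of disks does not. Is Ball Packing NP-hard for $d=2$?

The reduction uses exponentially many balls, so the complexity for $k$ given in unary remains open. It also uses sides of very different lengths. Is the problem hard for cubes? Finally, we do not know whether Ball Packing belongs to NP in any dimension $d\ge2$.
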